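\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qu}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Near-critical values over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative Sard theorem over every nonarchimedean local field. For polynomial maps of bounded degree, we obtain an optimal bound, uniform in the coefficients, for the metric entropy of the set of near-critical values. We deduce the counterpart of Yomdin's inequality for maps of finite smoothness $k$. In characteristic $0$ it has the same form as over the reals. In characteristic $p$ it holds with $\min(k,p)$ in place of $k$, up to a factor $\eps^{-o(1)}$. As applications, we find the largest possible dimension of a set of critical values, and we answer a question of Taylor, Varadarajan, Virtanen and Weisbart on stably non-critical values.
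\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Sard's theorem says that the critical values of a smooth enough map are negligible. Over the reals, Yomdin turned this statement into an inequality, which counts the balls needed to cover the values taken where the differential is almost degenerate. The aim of this article is to prove such an inequality over every nonarchimedean local field. The difficult case is that of positive characteristic, where Sard's theorem may fail even for polynomials, and where no cell decomposition is available.

Let us first recall the real situation. Let $f$ be a $C^k$ map from the unit ball of $\RR^n$ to $\RR^m$, whose derivatives of order $k$ are bounded by $1$. Given $\Lambda_1\ge\dots\ge\Lambda_n\ge0$, the set $\Sigma(f,\Lambda)$ of near-critical points consists of the points where, for each $l$, the $l$th singular value of $Df$ is at most $\Lambda_l$. Denoting by $M(\eps,Y)$ the metric entropy of $Y$, that is, the least number of balls of radius $\eps$ covering $Y$, one has for $\eps\le1$
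\begin{equation}\label{eq.real}
M\bigl(\eps,f(\Sigma(f,\Lambda))\bigr)\le C\prod_{l=1}^n\max\Bigl(\eps^{-1/k},\frac{\Lambda_l}{\eps}\Bigr)
\end{equation}
(see \cite{Yo}, \cite[Chapter 9]{YC}; the right hand side is usually written as the comparable sum $\sum_i\Lambda_1\cdots\Lambda_i\,\eps^{-i-(n-i)/k}$).

To prove \eqref{eq.real}, one replaces $f$ by a Taylor polynomial on each ball of radius $\eps^{1/k}$. One is left with a bound for polynomial maps $T$ on the unit ball,
\begin{equation}\label{eq.realpol}
M\bigl(\eps,T(\Sigma(T,\Lambda))\bigr)\le C\prod_{l=1}^n\max\Bigl(1,\frac{\Lambda_l}{\eps}\Bigr),
\end{equation}
in which $C$ depends only on the dimensions and the degree. This bound comes from Vitushkin's variations, and ultimately from counting connected components.

\medskip

Over a nonarchimedean local field $K$, much less is known. For analytic maps in characteristic $0$, the critical values have measure zero (see for instance \cite[Theorem 2.3.3]{BKL}). Taylor, Varadarajan, Virtanen and Weisbart \cite[Theorem 2.5]{TVVW} proved the same in characteristic $p>n-m+1$. This condition was suggested by Deligne, by analogy with real maps of finite smoothness, and an example of his shows that it is needed. For $C^k$ maps, Johnsrude \cite[Theorem 11.10]{Jo} proved a weak Sard theorem, in which the rank is assumed small on a whole ball. The work closest to ours is that of Lapid and Shusterman \cite[Appendix A]{LS}. They give a quantitative Sard theorem in every characteristic, for analytic maps between manifolds of the same dimension. To our knowledge, no counterpart of \eqref{eq.real} was known for general $n$ and $m$, even over $\mathbb Q_p$.

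Let $p$ be the characteristic of $K$ if it is positive, and put $p=\infty$ otherwise. Our first main result (Theorem \ref{t.pol}) implies that a polynomial map $T$ sending the unit ball of $K^n$ into that of $K^m$ satisfies, on that ball,
\begin{equation}\label{eq.intropol}
M\bigl(\eps,T(\Sigma(T,\Lambda))\bigr)\le C\prod_{l=1}^n\max\Bigl(\eps^{-1/p},\frac{\Lambda_l}{\eps}\Bigr),
\end{equation}
where $C$ depends only on $K$, the dimensions and the degree. Thus polynomials in characteristic $p$ obey the law of real $C^p$ maps, which gives a quantitative form to Deligne's analogy. The second one (Theorem \ref{t.main}) is inequality \eqref{eq.real} over $K$, with $k$ replaced by $\min(k,p)$. In positive characteristic we obtain it only up to a factor $\eps^{-o(1)}$, which is a power of $\log(1/\eps)$ when $k\ne p$, and in particular for analytic maps.

In characteristic $0$, the cells of $p$-adic semialgebraic geometry can play the part of connected components. In positive characteristic there are two obstacles. The first is to find a substitute for cells. We use a theorem of Gabber on inseparable extensions of valuation rings (see \cite[Appendix A]{KST}) to write a near-critical value in a triangular normal form whose coefficients are, essentially, $p$th powers (Proposition \ref{p.normal}). By compactness, finitely many such forms suffice. The $p$th roots of their coefficients lie on algebraic sets of dimension at most $n$, and this accounts for the term $\eps^{-1/p}$.

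The second obstacle is that \eqref{eq.realpol} is false in characteristic $p$, already for cubic polynomials (Example \ref{e.cubic}). Applying \eqref{eq.intropol} to the Taylor polynomials on balls of radius $\eps^{1/k}$ therefore gives a wrong exponent. We prove instead a bound for the entropy of the \emph{graph} of $T$ over its near-critical points (Proposition \ref{p.graph}), in a form that can be iterated along a sequence of scales.

It follows that the values taken where $Df$ has rank at most $\nu$ form a set of upper Minkowski dimension at most
\[
\nu+\frac{n-\nu}{\min(k,p)}
\]
(Corollary \ref{c.sard}). We show in Section \ref{s.sharp} that this bound and \eqref{eq.intropol} are optimal. Finally, it is asked in \cite[Section 2.3]{TVVW} whether a polynomial map $K^n\to K^m$ with $p>n-m+1$ has a stably non-critical value, that is, a value with a neighbourhood free of critical values. Since our bounds do not depend on the size of the source, we find that almost every point of $K^m$ has this property (Corollary \ref{c.stable}).

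\section{Fields, entropy, near-critical points}\label{s.setting}

\begin{notn}
Throughout, $K$ is a nonarchimedean local field with valuation ring $\cO$, uniformizer $t$ and residue field $\FF_q$, and $|t|=1/q$. We write $p$ for the characteristic of $K$ if it is positive, and $p=\infty$ otherwise, with $1/\infty=0$. Vectors and matrices carry the maximum norm, and the Haar measure is normalized by $\vol(\cO^n)=1$. The integers $n,m$ are positive.

For real $r>0$, a \emph{ball of radius $r$} is a set $\{y;\ |y-x|\le r\}$. Such balls partition the space, and they do not change if $r$ is rounded down to an element of $q^\ZZ$.
\end{notn}

\begin{defn}
The \emph{entropy} $M(\eps,Y)$ of $Y\subseteq K^m$ is the number of balls of radius $\eps$ meeting $Y$. A \emph{box of size $(r,\eps)$} is the product of a ball of radius $r$ in $K^n$ and a ball of radius $\eps$ in $K^m$. For $G\subseteq K^n\times K^m$, we write $M(r,\eps;G)$ for the number of such boxes meeting $G$.
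\end{defn}

Let $A$ be an $m\times n$ matrix over any valued field, with valuation ring $V$. Let $\Delta_l$ be the largest absolute value of an $l\times l$ minor of $A$, with $\Delta_0=1$. The \emph{singular values} of $A$ are $\sigma_l(A)=\Delta_l/\Delta_{l-1}$ for $l$ at most the rank of $A$, and $\sigma_l(A)=0$ for larger $l$. Appending zero rows does not change them, so in proofs we may assume $m\ge n$.

\begin{lem}\label{l.pivot}
The sequence $(\sigma_l(A))_l$ is nonincreasing, and the following hold.
\begin{enumerate}
\item The rows of $A$ can be ordered so that, for each $l\ge0$, every row differs from a $V$-linear combination of the first $l$ rows by a vector of norm at most $\sigma_{l+1}(A)$.
\item For any $m\times n$ matrix $A'$, one has $\sigma_l(A')\le\max(\sigma_l(A),|A'-A|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Row and column operations that are invertible over $V$ preserve the $\Delta_l$. If $A\neq0$, put first a row containing an entry of largest absolute value, and clear the column of that entry by subtracting $V$-multiples of this row from the others. The other rows then have singular values $\sigma_2,\sigma_3,\dots$. Induction gives (1) and the Smith normal form of $A$. The latter shows that $\sigma_l(A)$ is the distance from $A$ to the matrices of rank $<l$, whence (2).
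\end{proof}

\begin{defn}
In what follows, $\Lambda$ denotes a sequence of real numbers $\Lambda_1\ge\dots\ge\Lambda_n\ge0$. For a differentiable map $f$ from an open subset of $K^n$ to $K^m$, the set of \emph{$\Lambda$-critical points} is
\[
\Sigma(f,\Lambda):=\{x;\ \sigma_l(Df(x))\le\Lambda_l\text{ for }l=1,\dots,n\}.
\]
We also put
\[
W_\Lambda(r,\eps):=\prod_{l=1}^n\max\Bigl(\frac1r,\frac{\Lambda_l}{\eps}\Bigr).
\]
\end{defn}

\begin{defn}\label{d.smooth}
Let $k>1$ be real. A differentiable map $f\colon\cO^n\to\cO^m$ is \emph{$k$-smooth} if, for every ball $B\subseteq\cO^n$ of radius $r\le1$, there is a polynomial map $T_B$ of degree $<k$ such that
\[
|f-T_B|\le r^k\quad\text{and}\quad|Df-DT_B|\le r^{k-1}\quad\text{on }B.
\]
\end{defn}

\begin{rem}\label{r.smooth}
For integer $k$, this corresponds to the real class $C^{k-1,1}$. By Taylor's formula, a $C^k$ map on $\cO^n$ in the sense of \cite{Sch,BGN} becomes $k$-smooth after multiplication by a nonzero constant. Power series whose coefficients lie in $\cO$ and tend to $0$ are $k$-smooth for every $k$. Hence so is any analytic map, locally and after rescaling.

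If $f$ is $k$-smooth, then $T_{\cO^n}$ is bounded by $1$ on $\cO^n$. All norms on the space of polynomials of degree $<k$ being equivalent, $|Df|$ is bounded by a constant depending only on $K,n,k$.
\end{rem}

\section{Entropy of algebraic sets}

We need a uniform version of the estimates of Serre \cite[\S3]{Se} and Oesterl\'e \cite{Oe} for the reductions of a variety. Here is a short proof, valid in every characteristic.

\begin{lem}\label{l.alg}
Let $N>n$ and $Z\subseteq\cO^N$. Assume that for every set $I$ of $n+1$ coordinates, some nonzero polynomial $R_I$ of degree at most $D$ in these coordinates vanishes on $Z$. Then $M(\rho,Z)\le C\rho^{-n}$ for $\rho=q^{-s}$, $s\in\NN$, where $C$ depends only on $N$ and $D$.
\end{lem}

\begin{proof}
The polynomial $\psi(w)=(w^q-w)/t$ maps $\cO$ to $\cO$. It multiplies by $q$ the distance between two points of the same residue class. So $|w-w'|\le\rho$ if and only if the iterates $\psi^j(w)$ and $\psi^j(w')$ agree modulo $t$ for $0\le j<s$. For $a\in\cO^N$, the polynomial
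\[
\chi_a(w)=\prod_{i=1}^N\prod_{j=0}^{s-1}\Bigl(1-\bigl(\psi^j(w_i)-\psi^j(a_i)\bigr)^{q-1}\Bigr)
\]
is therefore congruent modulo $t$, on $\cO^N$, to the indicator function of the ball of radius $\rho$ around $a$. Its degree is at most $L:=Nq^s$. If $a_1,\dots,a_M\in Z$ lie in distinct balls, the matrix $(\chi_{a_i}(a_j))$ is invertible. Thus $M(\rho,Z)$ is at most the dimension of the space of functions on $Z$ given by polynomials of degree at most $L$.

Fix a monomial order refining the degree. That space is spanned by the monomials of degree at most $L$ which are not divisible by the leading monomial of any $R_I$. Such a monomial has at most $n$ exponents $\ge D$, so there are at most $\binom Nn D^N(L+1)^n$ of them.
\end{proof}

\section{A normal form modulo \texorpdfstring{$p$}{p}th powers}\label{s.normal}

In this section, $F$ is a henselian valued field of characteristic $p>0$ and arbitrary rank, with valuation ring $V$. We fix a subfield $F_0$ containing $F^p$ such that $[F:F_0]$ is finite. Every field between $F_0$ and $F$ is henselian, being algebraic over $F^p$.

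The next two lemmas come from Gabber's proof of the Cartier isomorphism for valuation rings \cite[Appendix A]{KST}. Its valuation-theoretic core is Lemma \ref{l.gabber}, which we prove in the appendix.

\begin{lem}\label{l.tower}
Let $F_0\subseteq E_0\subseteq\dots\subseteq E_s\subseteq F$ be fields with $[E_l:E_{l-1}]\le p$, and let $S_l\subseteq V\cap E_l$ be finite sets. Then there are $u_l\in V\cap E_l$ such that, for $1\le l\le s$,
\[
E_l=E_{l-1}(u_l)\quad\text{and}\quad S_l\subseteq(V\cap E_0)[u_1,\dots,u_l].
\]
\end{lem}

\begin{proof}
By Lemma \ref{l.gabber}, there is a generator $u_s\in V$ of $E_s$ over $E_{s-1}$ such that the elements of $S_s$ are polynomials in $u_s$ over $V\cap E_{s-1}$ (take $u_s=0$ if $E_s=E_{s-1}$). Add their coefficients to $S_{s-1}$, and use induction on $s$.
\end{proof}

\begin{lem}\label{l.cartier}
Let $F_0\subseteq E\subseteq F$ be a field, $\mu\in V\cap E$, and $z,b_i,x_i\in V$ for $1\le i\le n$. If $\partial z=\mu\sum_ib_i\,\partial x_i$ for every $E$-derivation $\partial$ of $F$, then $z\in(V\cap E)+\mu V$.
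\end{lem}

\begin{proof}
Apply Lemma \ref{l.tower} to a tower of $s$ extensions of degree $p$ from $E$ to $F$. We get a ring $R=(V\cap E)[u_1,\dots,u_s]\subseteq V$ containing $z$, the $b_i$ and the $x_i$. The monomials $u^\alpha$ with $0\le\alpha_j<p$ form a basis of $F$ over $E$. Since $u_j^p\in V\cap E$, they also form a basis of $R$ over $V\cap E$.

The $E$-derivations $\partial/\partial u_j$ of $F$ preserve $R$, so $\partial z/\partial u_j\in\mu R$. Writing $z=\sum z_\alpha u^\alpha$, we find $\alpha_jz_\alpha\in\mu V$ for all $j$ and $\alpha$. Hence $z_\alpha\in\mu V$ for $\alpha\neq0$.
\end{proof}

\begin{prop}[Normal form]\label{p.normal}
Let $T\colon F^n\to F^m$ be a polynomial map with coefficients in $F_0$, and let $x\in V^n$ satisfy $T(x)\in V^m$. Let $\lambda_0=1$ and $\lambda_1,\dots,\lambda_{n+1}\in F_0$. Assume that
\begin{equation}\label{eq.adm}
\begin{gathered}
1\ge|\lambda_1|\ge\dots\ge|\lambda_{n+1}|>0,\\
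\sigma_l(DT(x))\le|\lambda_l|\quad\text{whenever }|\lambda_l|<1.
\end{gathered}
\end{equation}
Then there are $u\in V^n$ and polynomial maps $P_l$ in $l$ variables, with coefficients in $V\cap F_0$, such that
\[
\Bigl|T(x)-\sum_{l=0}^n\lambda_lP_l(u_1,\dots,u_l)\Bigr|\le|\lambda_{n+1}|.
\]
\end{prop}

\begin{proof}
Assume $m\ge n$, and order the rows of $DT(x)$ as in Lemma \ref{l.pivot}. Put $y=T(x)$ and $F_l=F_0(y_1,\dots,y_l)$. We construct $c_l\in(V\cap F_l)^m$ and $z_l\in V^m$ such that, for $0\le l\le n+1$,
\begin{equation}\label{eq.rec}
y=\sum_{j<l}\lambda_jc_j+\lambda_lz_l.
\end{equation}
We start with $z_0=y$. Assume that \eqref{eq.rec} holds for some $l\le n$, and put $\mu=\lambda_{l+1}/\lambda_l$. It is enough to write $z_l=c_l+\mu z_{l+1}$. If $|\lambda_{l+1}|=1$, then $\mu$ is a unit and we take $c_l=0$.

Otherwise $\sigma_{l+1}(DT(x))\le|\lambda_{l+1}|$. So there is a matrix $b$ over $V$ such that each row of $DT(x)-\lambda_{l+1}b$ is a linear combination of the first $l$ rows of $DT(x)$. Let $\partial$ be an $F_l$-derivation of $F$. We have $\partial y=DT(x)\,\partial x$ and $\partial y_1=\dots=\partial y_l=0$, hence $\partial y=\lambda_{l+1}b\,\partial x$. On the other hand, $\partial y=\lambda_l\,\partial z_l$ by \eqref{eq.rec}. Thus $\partial z_l=\mu b\,\partial x$, and Lemma \ref{l.cartier}, applied to each entry of $z_l$, gives $c_l$ and $z_{l+1}$.

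Finally, Lemma \ref{l.tower} for the tower $F_0\subseteq\dots\subseteq F_n$ provides $u$ and the $P_l$ with $c_l=P_l(u_1,\dots,u_l)$.
\end{proof}

\section{Near-critical values of polynomial maps}\label{s.pol}

The following theorem gives \eqref{eq.intropol} when $r=\delta=1$. In this section, constants depend only on $K$, the numbers of variables and polynomials, and the degree $d$.

\begin{thm}\label{t.pol}
Let $T\colon K^n\to K^m$ be a polynomial map of degree at most $d$. Let $B\subseteq K^n$ be a ball of radius $r$, and $B'\subseteq K^m$ a ball of radius $\delta$. Then for every $\Lambda$ and $0<\eps\le\delta$,
\begin{equation}\label{eq.pol}
M\bigl(\eps,T(\Sigma(T,\Lambda)\cap B)\cap B'\bigr)\le C\prod_{l=1}^n\max\Bigl(\Bigl(\frac\delta\eps\Bigr)^{1/p},\frac{\min(\delta,r\Lambda_l)}{\eps}\Bigr).
\end{equation}
\end{thm}

\begin{rem}\label{r.normalize}
Rounding the radii and the nonzero $\Lambda_l$ down to elements of $q^\ZZ$ does not change the left hand side, and changes the right hand side by a bounded factor. After affine changes of variables, which replace $\Lambda$ by $r\Lambda/\delta$, we may thus assume $B=\cO^n$, $B'=\cO^m$ and $r=\delta=1$.
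\end{rem}

We begin with characteristic $0$, where we use the following facts on semialgebraic sets, that is, sets definable with parameters in the field $K$ (see \cite{De,vdD,SvdD}, and also \cite{Cl} for finite extensions).
\begin{itemize}
\item[(a)] For a semialgebraic family of subsets of $K$, there are integers $N_0,e$ such that each member is a union of at most $N_0$ cells. A cell is a point or a nonempty open set
\[
\{y;\ \alpha<|y-c|<\beta,\ y-c\in\lambda(K^\times)^e\},
\]
with $0\le\alpha<\beta\le\infty$ and $\lambda\neq0$. Here $(K^\times)^e$ is the group of $e$th powers.
\item[(b)] A semialgebraic surjection has a semialgebraic section.
\item[(c)] A semialgebraic function of one variable is analytic near all but finitely many points of its domain.
\end{itemize}

\begin{lem}\label{l.zero}
Assume $p=\infty$. Let $h,g_1,\dots,g_N$ be polynomials on $K^n$ of degree at most $d$, and let $\gamma\in K^\times$. Let $S$ be the set of $x\in K^n$ such that $|g_j(x)|\le1$ for all $j$ and $\nabla h(x)\in\gamma\sum_j\cO\,\nabla g_j(x)$. Then $M(|\gamma|,h(S))\le C$.
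\end{lem}

\begin{proof}
The sets $Y=h(S)$ form a semialgebraic family, with $\gamma$ and the coefficients as parameters. By (b), there is a semialgebraic family of maps $s\colon Y\to S$ with $h(s(y))=y$. Put $\varphi_j=g_j\circ s\colon Y\to\cO$. At a point near which $s$ is analytic, the chain rule gives $1\in\gamma\sum_j\cO\varphi_j'(y)$. By (c), up to a finite set, $Y$ is therefore the union of the open sets $Y_j$ on which $s$ is analytic and $|\varphi_j'|\ge1/|\gamma|$.

Each point of $Y_j$ is isolated in its fibre under $\varphi_j$. By (a), these fibres have a bounded number of isolated points. The change of variables formula gives $\vol(Y_j)/|\gamma|\le\int_{Y_j}|\varphi_j'|\le C_1$, so that $\vol(Y)\le C_2|\gamma|$.

Now consider an open cell contained in $Y$. With each of its points $y$ it contains the ball of radius $\theta|y-c|$ around $y$, where $\theta>0$ depends only on $K$ and $e$. So this cell lies in a ball of radius $C_3\vol(Y)$ around $c$, and we conclude by (a).
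\end{proof}

The last paragraph is the one-dimensional case of the Vitushkin--Ivanov bound for entropy in terms of variations. A nonarchimedean form of that bound in all dimensions, in equicharacteristic $0$, is due to Comte and Halupczok \cite{CH}.

\begin{proof}[Proof of Theorem \ref{t.pol} in characteristic $0$]
We normalize as in Remark \ref{r.normalize}, choose $\tau\in K$ with $|\tau|=\eps$, and put $\Lambda_l=0$ for $l>n$. At the cost of a factor $m!$, we consider only the points $x\in\Sigma(T,\Lambda)\cap\cO^n$ with $T(x)\in\cO^m$ at which the given order of the rows of $DT(x)$ satisfies Lemma \ref{l.pivot}(1).

Fix $l\le m$ and $b_1,\dots,b_{l-1}\in K$. Consider those of our points where $|T_i-b_i|\le\eps$ for all $i<l$. There,
\[
\nabla T_l\in\sum_{i<l}\cO\,\nabla T_i+\gamma\cO^n,\qquad\text{where }|\gamma|=\max(\eps,\Lambda_l).
\]
So Lemma \ref{l.zero} applies to $h=T_l$, the $g_j$ being $x_1,\dots,x_n$ and the $(T_i-b_i)/\tau$. Hence on these points $T_l$ meets at most $C\max(1,\Lambda_l/\eps)$ balls of radius $\eps$. It also meets at most $1/\eps$ of them. Multiplying these bounds for $l=1,\dots,m$ gives \eqref{eq.pol}.
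\end{proof}

In positive characteristic we prove a stronger statement, which also keeps track of the source.

\begin{prop}\label{p.graph}
Assume $p<\infty$. With the notation of Theorem \ref{t.pol}, put $r'=r(\eps/\delta)^{1/p}$ and
\[
G=\{(x,T(x));\ x\in\Sigma(T,\Lambda)\cap B,\ T(x)\in B'\}.
\]
Then
\[
M(r',\eps;G)\le C\,\frac{W_\Lambda(r',\eps)}{W_\Lambda(r,\delta)}.
\]
\end{prop}

This implies Theorem \ref{t.pol}, because the quotient is exactly the product in \eqref{eq.pol}. Indeed, $\eps/\delta\le r'/r$, so the $l$th factor of each equals $\delta/\eps$ if $r\Lambda_l\ge\delta$, and $\max(r/r',r\Lambda_l/\eps)$ otherwise.

\begin{proof}
We normalize as in Remark \ref{r.normalize}. Decreasing $\eps$ by a bounded factor, we may also assume that $r'=\rho\in q^{-\NN}$ and $\eps=\rho^p$. We have to show
\begin{equation}\label{eq.goal}
M(\rho,\eps;G)\le C\prod_{l=1}^n\max\Bigl(\frac1\rho,\frac{\min(1,\Lambda_l)}\eps\Bigr).
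\end{equation}

\medskip
{\bf Step 1.}
Put $\lambda_0=1$, and choose $\lambda_1,\dots,\lambda_{n+1}\in K$ with
\[
|\lambda_l|=\min(1,\max(\eps,\Lambda_l))\ \text{ for }l\le n,\qquad|\lambda_{n+1}|=\eps.
\]
Since $K=\FF_q(\!(t)\!)$, we have the following property:
\begin{itemize}
\item[$(*)$] every element of $K$ can be written as $\sum_{i=0}^{p-1}t^ih_i^p$, and such a sum lies in $\cO$ if and only if all the $h_i$ do.
\end{itemize}
Decompose in this way the coefficients of $T$ and $\lambda_1,\dots,\lambda_{n+1}$, and let $a$ be the tuple of all the resulting $h_i$. Its length depends only on $p,n,m,d$. Conversely, any tuple $a$ of this length determines a map $T$ and elements $\lambda_l$.

We call a pair $(a,x)$ \emph{admissible} if $x\in\cO^n$, $T(x)\in\cO^m$ and \eqref{eq.adm} holds. This is a first order condition in the language of valued fields with the constant $t$. For our tuple $a$, it is satisfied whenever $(x,T(x))\in G$.

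\medskip
{\bf Step 2.}
A \emph{pattern} consists of the following data, in which $A$, $X=(X_1,\dots,X_n)$, $H=(H_1,\dots,H_N)$ and $U=(U_1,\dots,U_n)$ are tuples of variables, $A$ has the length of $a$, and $N$ is arbitrary:
\begin{itemize}
\item[-] for $0\le l\le n$, a tuple $Q_l\in\FF_p[t][H,U_1,\dots,U_l]^m$;
\item[-] for each set $I$ of $n+1$ variables among $X,H,U$, a polynomial $R_I\in\FF_p[t][A,I]$.
\end{itemize}
A pair $(a,x)$ \emph{fits} the pattern if each polynomial $R_I(a,\cdot)$ is nonzero, and if there are $h\in\cO^N$ and $u\in\cO^n$ such that all the $R_I(a,\cdot)$ vanish at $(x,h,u)$ and
\begin{equation}\label{eq.fit}
\Bigl|T(x)-\sum_{l=0}^n\lambda_lQ_l(h_1^p,\dots,h_N^p,u_1,\dots,u_l)\Bigr|\le|\lambda_{n+1}|.
\end{equation}
There are countably many patterns, and fitting a given one is a first order condition. We claim that there is a finite set of patterns, depending only on $K,n,m,d$, such that every admissible pair fits one of them.

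\medskip
{\bf Step 3.}
Suppose that the claim is false. Enumerate the patterns, and choose for each $s$ an admissible pair fitting none of the first $s$. By \L o\'s's theorem, these pairs define an admissible pair $(a,x)$ fitting no pattern in a nonprincipal ultrapower $K^*$ of $K$. The field $K^*$ is henselian and satisfies $(*)$.

Let $F$ be the relative algebraic closure of $\FF_p(t,a,x)$ in $K^*$, with valuation ring $V$, and let $F_0=F^p(t)$. The field $F$ is henselian. It has finite transcendence degree over $\FF_p$, so $[F:F^p]$ is finite. By the definition of $a$, the coefficients of $T$ and the $\lambda_l$ lie in $F_0$. Hence Proposition \ref{p.normal} applies, and gives $u\in V^n$ and maps $P_l$ with coefficients in $V\cap F_0$.

Each of these coefficients is a sum $\sum_{i<p}t^ih_i^p$ with $h_i\in F$, and $h_i\in V$ by $(*)$. Collecting all these $h_i$ in a tuple $h$, we obtain \eqref{eq.fit} for suitable $Q_l$. Moreover, $F$ has transcendence degree at most $n$ over $\FF_p(t,a)$. So any $n+1$ entries of $(x,h,u)$ satisfy a nonzero polynomial equation over $\FF_p[t,a]$, which provides the $R_I$. Thus $(a,x)$ fits a pattern. This contradiction proves the claim.

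\medskip
{\bf Step 4.}
We return to the tuple $a$ of Step 1. By the claim, it is enough to treat the points $x$ for which $(a,x)$ fits one given pattern. For each of them choose witnesses $h$ and $u$. By Lemma \ref{l.alg}, the points $(x,h,u)$ meet at most $C\rho^{-n}$ balls of radius $\rho$. We cut each of these balls into pieces by prescribing, for every $l$, the coordinate $u_l$ to within $\min(\rho,\eps/|\lambda_l|)$. The total number of pieces is at most
\[
C\rho^{-n}\prod_{l=1}^n\max\Bigl(1,\frac{\rho|\lambda_l|}{\eps}\Bigr),
\]
which is the right hand side of \eqref{eq.goal}.

Let $(x,h,u)$ and $(x',h',u')$ lie in the same piece. Then $|x-x'|\le\rho$ and $|h_i^p-h_i'^p|\le\rho^p=\eps$. Also, for $j\le l$,
\[
|\lambda_l|\,|u_j-u_j'|\le|\lambda_j|\,|u_j-u_j'|\le\eps.
\]
The map $Q_l$ has coefficients in $\cO$, so it is $1$-Lipschitz on the unit ball, and it involves no $U_j$ with $j>l$. Hence \eqref{eq.fit} gives $|T(x)-T(x')|\le\eps$. Each piece therefore accounts for a single box of size $(\rho,\eps)$, which proves \eqref{eq.goal}.
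\end{proof}

The product in \eqref{eq.pol} stays bounded when $r$ grows. This yields the following global statement, whose second part answers the question of \cite[Section 2.3]{TVVW}.

\begin{cor}\label{c.stable}
Let $T\colon K^n\to K^m$ be a polynomial map of degree at most $d$. For $0\le\nu\le n$, let $Y_\nu$ be the image of the set of all $x\in K^n$ where $DT(x)$ has rank at most $\nu$.
\begin{enumerate}
\item For every ball $B'$ of radius $\delta$ and every $0<\eps\le\delta$,
\[
M(\eps,Y_\nu\cap B')\le C(\delta/\eps)^{\nu+(n-\nu)/p}.
\]
\item If $m\le n$ and $p>n-m+1$, then the closure of the set $Y_{m-1}$ of critical values has measure zero. So the stably non-critical values form a dense open subset of $K^m$ of full measure.
\end{enumerate}
\end{cor}

\begin{proof}
Given a ball $B\subseteq K^n$, apply Theorem \ref{t.pol} with $\Lambda_l=\sup_B|DT|$ for $l\le\nu$ and $\Lambda_l=0$ for $l>\nu$. The product is at most $(\delta/\eps)^{\nu+(n-\nu)/p}$, whatever $B$ is. Letting $B$ exhaust $K^n$ proves (1). In (2) the exponent is less than $m$, and a set has the same entropy as its closure.
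\end{proof}

\section{Nonarchimedean Yomdin inequality}\label{s.yomdin}

Before turning to smooth maps, we note that the term $\eps^{-1/p}$ cannot be avoided by bounding the degree.

\begin{ex}\label{e.cubic}
In characteristic $p$, consider the cubic polynomial
\[
x_p+\sum_{i=1}^{p-1}z_i(x_{i+1}-x_1x_i).
\]
For every $s\in K$, its gradient vanishes at the point given by $x_i=s^i$ and $z_i=-s^{p-1-i}$, where it takes the value $s^p$. So a single Taylor polynomial may have infinitely many critical values even when $k<p$.
\end{ex}

The next theorem is the counterpart of \eqref{eq.real} and the main result of this article. In this section, constants depend only on $K,n,m,k$.

\begin{thm}[Quantitative Sard theorem]\label{t.main}
Let $f\colon\cO^n\to\cO^m$ be $k$-smooth, and put $\kappa=\min(k,p)$. For every $\Lambda$ and $0<\eps\le1$,
\[
M\bigl(\eps,f(\Sigma(f,\Lambda))\bigr)\le C\,L(\eps)\prod_{l=1}^n\max\Bigl(\eps^{-1/\kappa},\frac{\Lambda_l}\eps\Bigr),
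\]
where
\[
L(\eps)=\begin{cases}
1&\text{if }p=\infty,\\
(1+\log(1/\eps))^{C}&\text{if }p<\infty\text{ and }k\ne p,\\
\exp\bigl(C\sqrt{\log(1/\eps)}\bigr)&\text{if }k=p.
\end{cases}
\]
\end{thm}

\begin{proof}
The product in the statement is $W_\Lambda(\eps^{1/\kappa},\eps)$.

\medskip
{\bf Step 1.}
Let $B\subseteq\cO^n$ be a ball of radius $r\le1$, and let $\eta\ge r^k$. Put $\Lambda_l'=\max(\Lambda_l,r^{k-1})$. By Definition \ref{d.smooth} and Lemma \ref{l.pivot}(2),
\begin{equation}\label{eq.taylor}
|f-T_B|\le\eta\ \text{ on }B,\qquad\Sigma(f,\Lambda)\cap B\subseteq\Sigma(T_B,\Lambda').
\end{equation}
Moreover, since $r^{k-1}/\eta\le1/r$,
\begin{equation}\label{eq.sameW}
W_{\Lambda'}(r',\eta)=W_\Lambda(r',\eta)\quad\text{for all }r'\le r.
\end{equation}

If $p=\infty$, we now conclude as in \cite{Yo}. Take $r=\eps^{1/k}$ and $\eta=\eps$. By \eqref{eq.taylor}, \eqref{eq.sameW} and Theorem \ref{t.pol} with $B'=\cO^m$, each ball $B$ contributes at most $Cr^nW_\Lambda(r,\eps)$ to the entropy. There are at most $(q/r)^n$ such balls, so we are done. From now on $p<\infty$.

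\medskip
{\bf Step 2.}
Write $\eps=q^{-b}$. Given a real number $a_0\ge1$, to be chosen in Step 3, define
\[
b_0=0,\qquad a_j=a_0+\frac{b_j}p,\qquad b_{j+1}=\min(b,ka_j),
\]
and put $r_j=q^{-a_j}$, $\delta_j=q^{-b_j}$. The sequence $(b_j)$ is nondecreasing, and
\[
r_j^k\le\delta_{j+1},\qquad r_{j+1}=r_j(\delta_{j+1}/\delta_j)^{1/p}.
\]
Let $G$ be the graph of $f$ over $\Sigma(f,\Lambda)$, and $N_j=M(r_j,\delta_j;G)$. Since $\delta_0=1$, we have $N_0\le(q/r_0)^n\le q^nW_\Lambda(r_0,\delta_0)$.

Let $B\times B'$ be a box of size $(r_j,\delta_j)$ meeting $G$. We apply Step 1 with $r=r_j$ and $\eta=\delta_{j+1}$. If $(x,f(x))\in G\cap(B\times B')$, then $x\in\Sigma(T_B,\Lambda')$. Also $(x,T_B(x))$ lies in the same box of size $(r_{j+1},\delta_{j+1})$ as $(x,f(x))$, and in particular in $B\times B'$. By Proposition \ref{p.graph} and \eqref{eq.sameW}, the number of these smaller boxes is at most
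\[
C\,\frac{W_{\Lambda'}(r_{j+1},\delta_{j+1})}{W_{\Lambda'}(r_j,\delta_j)}\le C\,\frac{W_\Lambda(r_{j+1},\delta_{j+1})}{W_\Lambda(r_j,\delta_j)}.
\]
Hence $N_{j+1}/W_\Lambda(r_{j+1},\delta_{j+1})\le CN_j/W_\Lambda(r_j,\delta_j)$. If $J$ is an index with $b_J=b$, we obtain
\begin{equation}\label{eq.telescope}
M\bigl(\eps,f(\Sigma(f,\Lambda))\bigr)\le N_J\le q^nC^J\,W_\Lambda(q^{-a_0}\eps^{1/p},\eps).
\end{equation}

\medskip
{\bf Step 3.}
Until it reaches $b$, the sequence $(b_j)$ satisfies $b_{j+1}=ka_0+(k/p)b_j$. We choose $a_0$ according to the position of $k$.

If $k>p$, take $a_0=1$. The sequence grows geometrically, so we can take $J=O(\log(2+b))$, and $q^{-a_0}\eps^{1/p}=q^{-1}\eps^{1/\kappa}$.

If $k<p$, take $a_0=1+b(1/k-1/p)$. The recursion has the fixed point $b^*=b+kp/(p-k)$, and $b^*-b_j=(k/p)^jb^*$ as long as $b_j<b$. So again $J=O(\log(2+b))$ and $q^{-a_0}\eps^{1/p}=q^{-1}\eps^{1/\kappa}$.

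If $k=p$, take $a_0=\sqrt{1+b}$. Then we can take $J\le1+\sqrt{1+b}$.

In each case the theorem follows from \eqref{eq.telescope}, since $W_\Lambda(r/A,\eps)\le A^nW_\Lambda(r,\eps)$ for $A\ge1$.
\end{proof}

\begin{cor}\label{c.sard}
Let $f\colon\cO^n\to\cO^m$ be $k$-smooth, and put $\kappa=\min(k,p)$.
\begin{enumerate}
\item For $0\le\nu\le n$, the image of the set where $Df$ has rank at most $\nu$ has upper Minkowski dimension at most $\nu+(n-\nu)/\kappa$.
\item Assume $m\le n$ and $\kappa>n-m+1$. Let $0<\gamma\le1$ and $\eps=\gamma^{\kappa/(\kappa-1)}$. Then the $\eps$-neighbourhood of $f(\{\sigma_m(Df)\le\gamma\})$ has measure at most
\[
C\,L(\eps)\,\gamma^{1-(n-m)/(\kappa-1)}.
\]
In particular, the critical values of $f$ have measure zero.
\end{enumerate}
\end{cor}

\begin{proof}
Let $A\ge1$ be a bound for $|Df|$, as in Remark \ref{r.smooth}. For (1), apply Theorem \ref{t.main} with $\Lambda_l=A$ for $l\le\nu$ and $\Lambda_l=0$ for $l>\nu$. For (2), apply it with $\Lambda_l=A$ for $l<m$, $\Lambda_m=\gamma$ and $\Lambda_l=0$ for $l>m$. Since $\gamma/\eps=\eps^{-1/\kappa}$, the measure is at most a constant times $L(\eps)\,\eps^{1-(n-m+1)/\kappa}$, which is the stated bound.
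\end{proof}

For $k\le2$ the maps $T_B$ are affine. The argument of Step 1 then works in every characteristic, with the Smith normal form in place of Theorem \ref{t.pol}, and one can take $L=1$. The case $k=2$, $n=m$ gives a set of measure $O(\gamma)$ made of balls of radius $\gamma^2$, which is the order of the estimate in \cite{LS}. The following point is not settled here.

\begin{qu}
Does Theorem \ref{t.main} hold with $L=1$ in positive characteristic for $k>2$?
\end{qu}

\section{Optimality}\label{s.sharp}

Our first example shows that \eqref{eq.intropol} is attained, up to a constant, at all scales simultaneously.

\begin{ex}
Let $m=n$, let $\lambda_l\in\cO$ with $\Lambda_l:=|\lambda_l|$ nonincreasing, and let $\eps\in q^{-\NN}$. In characteristic $0$, the map $(\lambda_lx_l)_l$ attains \eqref{eq.intropol} with $C=1$. In characteristic $p$, take $T_l(x)=\lambda_lx_l+x_l^p$. Every point of $\cO^n$ is $\Lambda$-critical.

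The $p$ roots of the additive polynomial $\varphi(x)=\lambda x+x^p$ are at mutual distance $|\lambda|^{1/(p-1)}$. So if $\rho$ is the distance from $x$ to the nearest root, then $|\varphi(x)|=\max(\rho^p,|\lambda|\rho)$. The subgroup $\{x\in\cO;\ |\varphi(x)|\le\eps\}$ therefore has measure at most $p/\max(\eps^{-1/p},|\lambda|/\eps)$. Its index in $\cO$ is $M(\eps,\varphi(\cO))$, and consequently
\[
M(\eps,T(\cO^n))\ge p^{-n}\prod_{l=1}^n\max\Bigl(\eps^{-1/p},\frac{\Lambda_l}\eps\Bigr).
\]
\end{ex}

\begin{ex}\label{e.dim}
Let $0\le\nu<\min(n,m)$, $n'=n-\nu$ and $m'=m-\nu$. We construct a $k$-smooth map of constant rank $\nu$ whose image has Hausdorff dimension $\min(m,\nu+n'/\kappa)$. It is the product of the identity of $\cO^\nu$ with a map $g\colon\cO^{n'}\to\cO^{m'}$ such that $Dg=0$.

If $\kappa=p$, we use Deligne's example from \cite[Section 2.3]{TVVW} and put
\[
g_j(x)=\sum_{i=0}^{p-1}t^ix_{p(j-1)+i+1}^p,\qquad 1\le j\le m',
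\]
omitting the variables of index larger than $n'$. The image is obtained by letting a proportion $\min(1,n'/(pm'))$ of the $t$-adic digits vary freely. So it has dimension $\min(m',n'/p)$.

If $\kappa=k$, fix a set of representatives of $\FF_q$ in $\cO$ containing $0$. List the digits of $x\in\cO^{n'}$ as $d_0,d_1,\dots$, by increasing powers of $t$, and do the same in $\cO^{m'}$. Put $\theta=\max(1,km'/n')$. Let $g_0(x)$ have the digit $d_s$ in place $\lceil\theta s\rceil$, and $0$ in the other places. If $|x-x'|\le q^{-j}$, then $g_0(x)$ and $g_0(x')$ agree in all places $<kjm'$. So $g=tg_0$ satisfies $|g(x)-g(x')|\le|x-x'|^k$. It is thus $k$-smooth with $Dg=0$, and its image has dimension $m'/\theta=\min(m',n'/k)$.
\end{ex}

\begin{rem}
Let $m\le n$ and $\nu=m-1$. If $\kappa\le n-m+1$, the image in Example \ref{e.dim} contains a ball. Together with Corollary \ref{c.sard}, this shows that the critical values of all $k$-smooth maps $\cO^n\to\cO^m$ have measure zero if and only if $\min(k,p)>n-m+1$. The endpoint differs from the real one: by a theorem of Bates \cite{Ba}, the class $C^{n-m,1}$ is enough over $\RR$.
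\end{rem}

\section{Appendix: Inseparable extensions of valuation rings}

The following lemma is due to Gabber (see \cite[Appendix A]{KST}). We include a proof in the henselian case, which is the one used in Section \ref{s.normal}.

\begin{lem}\label{l.gabber}
Let $E\subset E'$ be a purely inseparable extension of degree $p$ of henselian valued fields, with valuation rings $V\subset V'$. Then every finite subset of $V'$ is contained in $V[u]$ for some $u\in V'\setminus E$.
\end{lem}

\begin{proof}
Fix $z\in E'\setminus E$, and extend the valuation to an algebraic closure.

\medskip
Case (1): the set $\{|z-c|;\ c\in E\}$ has no least element. Let $\beta$ be algebraic over $E$ of degree $<p$. Since $E$ is henselian and $z$ is purely inseparable, all conjugates of $\beta$ are at the same distance from $z$. Their mean $c_0$ lies in $E$ and satisfies $|z-c_0|\le|z-\beta|$. So some $c\in E$ is strictly closer to $z$ than $\beta$ is.

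Write each nonzero element of the given set as $g(z)$, with $g$ a polynomial over $E$ of degree $<p$. Choose $c\in E$ strictly closer to $z$ than all the roots $\beta$ of these polynomials. Choose $c'\in E$ strictly closer still, and put $b=c'-c$, so that $|b|=|z-c|$. Then $u=(z-c)/b$ lies in $V'\setminus E$. As $|c-\beta|=|z-\beta|>|b|$, we have $|g(c)|=|g(z)|\le1$, and the polynomial
\[
g(c+bU)=g(c)\prod_\beta\Bigl(1+\frac{bU}{c-\beta}\Bigr)
\]
has coefficients in $V$. Its value at $u$ is $g(z)$.

\medskip
In the remaining cases, we may translate $z$ so that $|z|\le|z-c|$ for all $c\in E$.

\medskip
Case (2): $|z|\in|E^\times|$. We rescale so that $|z|=1$. The residue of $z$ then has degree $p$ over the residue field of $E$. So $|\sum_{i<p}c_iz^i|=\max_i|c_i|$ for $c_i\in E$, and $V'=V[z]$.

\medskip
Case (3): $|z|\notin|E^\times|$. We write the value groups $\Gamma\subset\Gamma'$ additively; the index is $p$. The nonzero terms of a sum $\sum_{i<p}c_iz^i$ have distinct values. So we may assume that the given set is nonempty and consists of elements of the group $E^\times z^\ZZ$ with values in $P:=\Gamma'_{>0}\setminus\Gamma$.

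For $\gamma,s\in P$, say that $\gamma$ \emph{generates} $s$ if $s\in\Gamma_{\ge0}+\NN\gamma$. It is enough to find $\gamma\in P$ generating the values of all the given elements. Indeed, the elements of $E^\times z^\ZZ$ with value in $\Gamma$ lie in $E$. So if $u\in E^\times z^\ZZ$ has value $\gamma$, each given element is a power of $u$ times an element of $V$.

Generation is reflexive and transitive, so we only need a common generator of two elements $\gamma_0\le s_0$ of $P$. Note that $\gamma$ generates $s$ whenever $p\gamma\le s$, because $s-i\gamma\in\Gamma$ for some $1\le i<p$. We may therefore assume $s_0<p\gamma_0$.

Starting from $\gamma_0,s_0$, replace a pair $\gamma\le s$ by the pair $\gamma,s-\gamma$ as long as $s-\gamma\notin\Gamma$. Both $\gamma_0$ and $s_0$ remain $\NN$-linear combinations of the current pair. If the process stops, then $s-\gamma\in\Gamma_{\ge0}$, and $\gamma$ is a common generator. If it does not stop, every finite sum of the successively subtracted elements is less than $\gamma_0+s_0<(p+1)\gamma_0$. One of these elements $\gamma$ then satisfies $p\gamma\le\gamma_0$, and is a common generator.
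\end{proof}

\end{document}
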